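\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,cite}
\usepackage[left=3.1cm,right=3.1cm,top=3.15cm,bottom=3.15cm]{geometry}

\newcommand{\N}{{\mathbb N}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title[A Weyl law for metric entropy]{A Weyl law for the metric entropy\\ of Sobolev and H\"older classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $\eps$-entropy of the unit ball of $W^{s,p}(\Omega)$ in $L^q(\Omega)$ is asymptotic to a constant multiple of $\eps^{-n/s}$, for all $s>0$ and $1\le p,q\le\infty$ for which the embedding is compact. This turns the two-sided estimates of Kolmogorov--Tikhomirov and Birman--Solomyak into an asymptotic formula. We determine how the constant depends on $\Omega$, express it through Shannon's rate-distortion function, and find its leading term for large smoothness.
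\end{abstract}

\maketitle

\begin{center}
\begin{minipage}{11cm}
\small
\tableofcontents
\end{minipage}
\end{center}

\section{Introduction}

\subsection{Overview}
The $\eps$-entropy $H(K,\eps)$ of a totally bounded subset $K$ of a normed space is the natural logarithm of the least number of closed balls of radius $\eps$ that cover $K$. Kolmogorov and Tikhomirov \cite{KT} set out to find its behavior, as $\eps\to0$, for the classical function classes. One may ask for the order of growth or for an asymptotic equivalent. For classes of finite smoothness the first question was answered long ago. The second has remained open outside a few special cases, see the discussion in \cite{DVDD,Don}.

\subsubsection{Orders of growth}
Throughout the paper $\Omega\subset\R^n$ is a bounded Lipschitz domain and
\begin{equation}\label{range}
1\le p,q\le\infty,\qquad s>0,\qquad s>\sigma:=n\Big(\frac1p-\frac1q\Big).
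\end{equation}
This is the range in which $W^{s,p}(\Omega)$ embeds compactly in $L^q(\Omega)$. Its unit ball $K$ satisfies
\begin{equation}\label{order}
c\,\eps^{-n/s}\le H(K,\eps)\le C\eps^{-n/s}\qquad\text{for small }\eps.
\end{equation}
This goes back to \cite{KT} for H\"older classes in the uniform norm and to Birman and Solomyak \cite{BS} for Sobolev classes. The general theory is in \cite{ET}. Later work on weights and irregular domains, such as \cite{Mieth,Vas}, also concerns orders of growth.

\subsubsection{Exact asymptotics}
For bounded $1$-Lipschitz functions on $[0,1]$ in the uniform norm, an explicit covering gives $H\sim\eps^{-1}\log2$, see \cite{KT}. If $p=q=2$, then $K$ is an ellipsoid in a Hilbert space and its entropy can be read from eigenvalue asymptotics. This was done by Donoho \cite{Don}, Luschgy and Pag\`es \cite{LP}, and Graf and Luschgy \cite{GL}. Allard and B\"olcskei \cite{AB1,AB2} obtained a second term in the Hilbert case, as well as precise estimates for ellipsoids in sequence spaces. Results in sequence spaces do not decide the question for functions, since wavelet isomorphisms change the constants. To our knowledge, it was not known in the remaining cases whether $\eps^{n/s}H(K,\eps)$ converges.

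\subsubsection{Weyl-type laws with two exponents}
Our starting point is the way in which Colasuonno and Squassina \cite[Section 6]{CS} count double phase eigenvalues, following \cite{Fri,PS}. They reduce the problem to quotients such as $\|\nabla u\|_p/\|u\|_q$ and squeeze the counting function between a superadditive invariant, the cogenus, and a subadditive one, the genus. Homotheties carry these invariants to small cubes, which then fill the domain. No linear spectral theory is involved. For $p\ne q$ this gives two-sided bounds whose exponents differ through $\sigma$. For $p=q$ and the cohomological index, an exact law is proved in \cite{Maz}.

We apply this scheme to metric entropy. The subadditive invariant is $H$ itself. The superadditive one is built from the modular of $L^q$, which, unlike the norm, is additive over disjoint sets. Most of the work consists in showing that the gap between the two invariants closes in the limit, for all $p$ and $q$.

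\subsection{Main results}
Write $s=m+\theta$, with $m$ an integer and $0\le\theta<1$, and fix any norm $|\cdot|$ on symmetric $m$-tensors. For $U\subset\R^n$ open, put
\[
[u]_U:=\|\nabla^mu\|_{L^p(U)}\ \text{ if }\theta=0,\qquad
[u]_U:=\Big\|\frac{\nabla^mu(x)-\nabla^mu(y)}{|x-y|^\theta}\Big\|_{L^p\left(U\times U,\frac{dx\,dy}{|x-y|^n}\right)}\ \text{ if }\theta>0,
\]
and $W^{s,p}(U):=\{u\in W^{m,p}(U):[u]_U<\infty\}$. For $p=\infty$ these are the Lipschitz and H\"older spaces. Let $W_c(U)$ consist of the functions in $W^{s,p}(\R^n)$ with compact support in $U$. Lower order terms are measured in
\[
Y:=W^{\lceil s\rceil-1,p}(\Omega)\cap L^q(\Omega).
\]
Let $X$ be a linear space with $W_c(\Omega)\subset X\subset W^{s,p}(\Omega)$, and let $\|\cdot\|$ be a norm on $X$ such that
\begin{equation}\label{adm}
[u]_\Omega\le\|u\|,\qquad \|v\|\le\|u\|+([v]_\Omega-[u]_\Omega)_++C\|v-u\|_Y\qquad\text{for all }u,v\in X.
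\end{equation}
If the unit ball $K$ of $X$ is bounded in $W^{s,p}(\Omega)$, we call it an \emph{admissible ball}. Condition \eqref{adm} holds when $\|u\|$ is an $\ell^r$-sum, $1\le r\le\infty$, of $[u]_\Omega$ and of continuous seminorms on $Y$. Hence the usual Sobolev and H\"older balls are admissible, with or without boundary conditions. We single out the classes
\begin{align*}
K_0(\Omega)&:=\{u\in W_c(\Omega):[u]_{\R^n}\le1\},\\
K_M(\Omega)&:=\{u\in W^{s,p}(\Omega):[u]_\Omega\le1,\ \|u\|_q\le M\},\qquad M>0.
\end{align*}
The second is admissible, and so is the first when $s$ is an integer. Entropy is taken in $L^q$ unless we say otherwise.

\begin{theorem}[Exact asymptotics]\label{main1}
If $K$ is an admissible ball or $K=K_0(\Omega)$, then the limit
\[
h(K):=\lim_{\eps\to0}\eps^{n/s}H(K,\eps)
\]
exists and is positive and finite.
\end{theorem}

\noindent
Equivalently, the dyadic entropy numbers of the embedding satisfy $k^{s/n}e_k\to(h(K)/\log2)^{s/n}$. When $q>p$, a function may spread its energy unevenly over small cubes, and these must then be described with different accuracies. For this reason a good covering at one value of $\eps$ does not directly produce good coverings at smaller values.

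\begin{theorem}[Weyl law]\label{main2}
There are constants $0<\kappa_0\le\kappa_1\le2^{n/s}\kappa_0$, depending only on $n,s,p,q$ and the tensor norm, with the following properties.
\begin{itemize}
\item[$(i)$] $h(K_0(\Omega))=\kappa_0|\Omega|^{1-\sigma/s}$, and $h(K_M(\Omega))=\kappa_1|\Omega|^{1-\sigma/s}$ for all large $M$.
\item[$(ii)$] $\kappa_0|\Omega|^{1-\sigma/s}\le h(K)\le\kappa_1|\Omega|^{1-\sigma/s}$ for every admissible ball $K$.
\item[$(iii)$] $\kappa_0=\kappa_1$ in each of the following cases: $s$ is not an integer; $s=1$; $n=1$; $p=2$ and the tensor norm is Euclidean.
\end{itemize}
\end{theorem}

\noindent
In the cases listed in $(iii)$, the leading term depends on the domain only through its volume, and it does not depend on boundary conditions or lower order terms. We do not know whether $\kappa_0=\kappa_1$ in the other cases.

Let $\mu$ be a finitely supported probability measure on $L^q$. Its rate-distortion function $\mathcal R(\mu,\eps)$ is the infimum of the mutual information $I(\mathsf U;\mathsf V)$ over finitely valued random functions such that $\mathsf U$ has law $\mu$ and $\mathbb E\|\mathsf U-\mathsf V\|_q^q\le\eps^q$. For $q=\infty$ the constraint is $\|\mathsf U-\mathsf V\|_\infty\le\eps$ almost surely. We put $Q_0:=(0,1)^n$.

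\begin{theorem}[Least favorable sources]\label{main3}
For $K$ as in Theorem~\ref{main1},
\[
H(K,\eps)\sim\sup_{\mu\text{ on }K}\mathcal R(\mu,\eps)\qquad\text{as }\eps\to0.
\]
If $s$ is an integer, then $\kappa_0=\sup\{\eps^{n/s}\mathcal R(\mu,\eps):\eps>0,\ \mu\text{ on }K_0(Q_0)\}$.
\end{theorem}

\noindent
For Sobolev ellipsoids, this relation between the entropies of Kolmogorov and Shannon is the basis of \cite{Don}. A relation of the same type for high powers of a fixed compact space is due to McEliece and Posner \cite{MP}. We have no closed formula for $\kappa_0$ or $\kappa_1$. However, their leading term for large smoothness is explicit and does not depend on $p$ and $q$.

\begin{theorem}[Large smoothness]\label{main4}
Let $s=m$ be an integer, let $|\nabla^mu|^2=\sum_{i_1,\dots,i_m}|\partial_{i_1}\cdots\partial_{i_m}u|^2$, and let $\omega_n$ be the volume of the unit ball of $\R^n$. Then, for $j=0,1$ and uniformly in $p,q\in[1,\infty]$,
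\[
\kappa_j=\frac{\omega_n}{n(2\pi)^n}\,m+O(\log m)\qquad\text{as }m\to\infty.
\]
\end{theorem}

\subsection{Plan of the paper}
Section~\ref{prel} collects the facts on function spaces and entropy that we need. In Section~\ref{count} we introduce the superadditive invariant and compare it with $H$. Sections~\ref{integer} and~\ref{frac} reduce a ball to a sum of classes on small cubes, for integer and for fractional $s$ respectively. In Section~\ref{weyl} we prove Theorems~\ref{main1} and~\ref{main2}, and in Section~\ref{const} we prove Theorems~\ref{main3} and~\ref{main4}.

\section{Preliminary results}\label{prel}

\subsection{Function spaces}
We define $\alpha$ and $b$ by
\begin{equation}\label{expo}
\alpha:=\frac ns,\qquad\frac1b:=\frac1\alpha+\frac1q,\qquad\text{so that}\qquad\frac1b-\frac1p=\frac{s-\sigma}n>0.
\end{equation}
For a finite vector $t$ and $0<r\le\infty$, $|t|_r$ is its $\ell^r$ (quasi-)norm. Cubes are open, with sides parallel to the axes.

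We use the following standard facts, see \cite[Chapter VI]{Stein} and \cite[Section 1.11]{Tri}. There is a bounded linear extension operator $E:W^{s,p}(\Omega)\to W^{s,p}(\R^n)$, and $W^{s,p}(\Omega)$ embeds compactly in $Y$. On $Q_0$, the distance in $W^{s,p}$ from $u$ to the polynomials of degree less than $s$ is at most $C[u]_{Q_0}$.

If $U_i\subset U$ are pairwise disjoint, then $|([u]_{U_i})_i|_p\le[u]_U$. If $w_r(x):=r^sw((x-x_0)/r)$, then
\begin{equation}\label{scal}
[w_r]_{x_0+rU}=r^{n/p}[w]_U,\qquad\|w_r\|_q=r^{n/b}\|w\|_q,\qquad\|\nabla^jw_r\|_p=r^{s-j+n/p}\|\nabla^jw\|_p.
\end{equation}

\subsection{Entropy}
When they are viewed as elements of $L^q$, functions are extended by zero. Thus all entropies are computed in $L^q(\R^n)$, which does not change their values. The letter $S$ always denotes a nonempty totally bounded subset of $L^q(\R^n)$. We set
\[
h^+(S):=\limsup_{\eps\to0}\eps^\alpha H(S,\eps),\qquad h^-(S):=\liminf_{\eps\to0}\eps^\alpha H(S,\eps).
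\]
These quantities are monotone in $S$ and do not increase under multiplication by a characteristic function. They vanish on bounded finite dimensional sets, and an affine similarity of $L^q(\R^n)$ of ratio $c$ multiplies them by $c^\alpha$. Moreover,
\begin{equation}\label{calc}
h^+(S\cup S')=\max\{h^+(S),h^+(S')\},\qquad h^+(S+S')^{\frac1{1+\alpha}}\le h^+(S)^{\frac1{1+\alpha}}+h^+(S')^{\frac1{1+\alpha}}.
\end{equation}
The inequality follows from $H(S+S',\eps)\le H(S,\lambda\eps)+H(S',(1-\lambda)\eps)$ by optimizing over $\lambda\in(0,1)$. From \eqref{order} we need only the upper bound, in the following form.

\begin{proposition}\label{BSprop}{\rm(cf.\ \cite{BS}, \cite[Section 3.3]{ET})}
Assume \eqref{range}. If $B$ is bounded in $W^{s,p}(\R^n)$, or more generally in the Besov space $B^s_{p,\infty}(\R^n)$, and $Q$ is a cube, then $H(\one_QB,\eps)=O(\eps^{-n/s})$.
\end{proposition}

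\begin{lemma}[Small sets]\label{small}
Let $B$ be bounded in $W^{s,p}(\R^n)$, with $[u]_{\R^n}\le a$ on $B$, and let $Z$ be compact. Then $h^+(\one_ZB)\le Ca^\alpha|Z|^{1-\sigma/s}$, with $C$ independent of $B$, $a$ and $Z$.
\end{lemma}

\begin{proof}
Let $Q_1,\dots,Q_N$ be the cubes of a grid of side $r$ whose closures meet $Z$. Then $Nr^n\to|Z|$ as $r\to0$. Round $[u]_{Q_i}$ up to a positive multiple $t_i$ of $a/N$, so that $|t|_p\le2a$. Only finitely many vectors $t$ occur, and by \eqref{calc} we may assume that $t$ is the same for all $u\in B$. After subtracting polynomials, which range in a bounded finite dimensional set, Proposition~\ref{BSprop} and \eqref{scal} give $h^+(\one_{Q_i}B)\le C(t_ir^{s-\sigma})^\alpha$. Cover $\one_{Q_i}B$ with accuracy $\eps_i:=\eps(t_i/|t|_b)^{b/q}$. Since $|(\eps_i)_i|_q=\eps$, we obtain
\[
h^+(\one_ZB)\le Cr^{(s-\sigma)\alpha}\sum_i(t_i\eps/\eps_i)^\alpha=C\big(r^{s-\sigma}|t|_b\big)^\alpha\le C\big((Nr^n)^{(s-\sigma)/n}|t|_p\big)^\alpha,
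\]
by \eqref{expo} and H\"older's inequality. Now let $r\to0$.
\end{proof}

\section{A superadditive counting function}\label{count}

\subsection{Definition and first properties}
We use the convention $r^\infty:=0$ for $0\le r\le1$ and $r^\infty:=\infty$ for $r>1$. Then the modular $\varrho(u):=\|u\|_q^q$ is convex and additive over disjoint supports for every $q\in[1,\infty]$. Put
\[
F(S):=\sup_\mu\ \inf_{v\in L^q(\R^n)}\Big(-\log\int e^{-\varrho(u-v)}\,d\mu(u)\Big)\ge0,
\]
where $\mu$ runs over the finitely supported probability measures on $S$. This is a separation number in the spirit of \cite{AS}, and it is related to the dual form of the rate-distortion function \cite{Ber}. The function $F$ is monotone and invariant under affine isometries of $L^q(\R^n)$ onto itself, and $F(\tau S)$ is non-decreasing in $\tau>0$. We set
\[
f^+(S):=\limsup_{\tau\to\infty}\tau^{-b}F(\tau S),\qquad f^-(S):=\liminf_{\tau\to\infty}\tau^{-b}F(\tau S).
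\]
A similarity of ratio $c$ multiplies $f^\pm$ by $c^b$. Finally, let
\[
\Lambda(h):=\inf_{r>0}\,(hr^{-\alpha}+r^q)=\Lambda(1)\,h^{b/\alpha},\qquad h\ge0.
\]
This is an increasing homeomorphism of $[0,\infty)$, equal to the identity if $q=\infty$.

We say that $S_1,\dots,S_N$ are \emph{disjointly supported} if there are pairwise disjoint measurable sets $U_i$ such that all elements of $S_i$ vanish outside $U_i$.

\begin{lemma}\label{basic}
We have $f^\pm(S)\le\Lambda(h^\pm(S))$. If $S_1,\dots,S_N$ are disjointly supported, then
\[
F(S_1+\dots+S_N)\ge F(S_1)+\dots+F(S_N),
\]
and the same inequality holds for $f^-$.
\end{lemma}

\begin{proof}
Given $\mu$, one ball of an optimal $\eps$-covering has measure at least $e^{-H(S,\eps)}$. Hence $F(\tau S)\le H(S,\eps)+(\tau\eps)^q$. With $\eps=r\tau^{-b/\alpha}$ this reads
\[
\tau^{-b}F(\tau S)\le r^{-\alpha}\eps^\alpha H(S,\eps)+r^q,
\]
which gives the first claim. For the second, use product measures and the inequality $\varrho(\sum_iu_i-v)\ge\sum_i\varrho(u_i-\one_{U_i}v)$.
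\end{proof}

\subsection{Tilings}
Suppose that the elements of $S$ vanish outside a cube $Q$. Divide $Q$ into $k^n$ equal cubes, let $a_j$ be the homothety of ratio $k$ that maps the $j$-th of them onto $Q$, and put
\[
S^{(k)}:=\Big\{\sum_{j=1}^{k^n}k^{-s}w_j\circ a_j\,:\,w_j\in S\Big\}.
\]
If $S\subset W_c(Q)$ is bounded in $W^{s,p}(\R^n)$, then \eqref{scal} shows that
\begin{equation}\label{lower}
\sup\{\|w\|_Y:w\in S^{(k)}\}\to0\qquad\text{as }k\to\infty.
\end{equation}
The next lemma corresponds to the homothety step in \cite[Section 6]{CS}. Arguments of this kind also give the existence of small deviation constants \cite{LS}.

\begin{lemma}\label{tile}
Let $Q_1,\dots,Q_N$ be disjoint cubes, and let the elements of $S_i$ vanish outside $Q_i$. Suppose that $S$ contains a translate of $S_1^{(k_1)}+\dots+S_N^{(k_N)}$ whenever all the $k_i$ are large. Then
\[
f^-(S)\ge\sum_i\sup_{\tau>0}\tau^{-b}F(\tau S_i)\ge\sum_if^+(S_i).
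\]
\end{lemma}

\begin{proof}
Fix $\tau_i>0$ and put $k_i:=\lfloor(\tau/\tau_i)^{b/n}\rfloor$. The map $w\mapsto k^{-s}w\circ a_j$ is a similarity of ratio $k^{-n/b}$. So, for large $\tau$, Lemma~\ref{basic} gives
\[
F(\tau S)\ge\sum_ik_i^nF(\tau k_i^{-n/b}S_i)\ge\sum_ik_i^nF(\tau_iS_i).
\]
It remains to note that $\tau^{-b}k_i^n\to\tau_i^{-b}$.
\end{proof}

\subsection{From the counting function to coverings}
We first turn a bound on $F$ into a code of variable length. The proof adapts the greedy covering argument of Lov\'asz \cite{Lov}.

\begin{lemma}\label{code}
Let $h^+(S)<\infty$ and $\varphi>f^+(S)$. For every large $\tau$ there are a finite set $V\subset L^q(\R^n)$ and a function $\ell:V\to[0,\infty)$, with $\sum_{v\in V}e^{-\ell(v)}\le1$, such that
\[
\min_{v\in V}\big\{\ell(v)+\varrho(\tau(u-v))\big\}\le\varphi\tau^b\qquad\text{for all }u\in S.
\]
\end{lemma}

\begin{proof}
Fix $\delta>0$ and $\varphi'$ with $(1+\delta)^bf^+(S)<\varphi'<\varphi$. Put $\tau':=(1+\delta)\tau$ and $L:=\lfloor\varphi'\tau^b\rfloor$, so that $F(\tau'S)\le L-2$ for large $\tau$. Let $T\subset S$ be a $\delta/\tau'$-net of $S$ with $\log\sharp T=O(\tau^\alpha)$.

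Let $\mu$ be the uniform measure on a nonempty set $T'\subset T$. By the definition of $F$, there is $v$ with $\int e^{-\varrho(\tau'(u-v))}d\mu\ge e^{1-L}$. If $T'_j:=\{u\in T':\varrho(\tau'(u-v))\le j\}$, then
\[
e^{1-L}\le e^{-L}+\sum_{j=1}^Le^{1-j}\mu(T'_j).
\]
Hence $\mu(T_j')\ge\pi_j:=e^{j-L-1}/L$ for some $j\in\{1,\dots,L\}$. Choose one such $j$, put $v$ in a list $V_j$, and remove $T_j'$ from $T'$. We start from $T'=T$ and repeat this step until nothing is left. Each entry of $V_j$ multiplies $\sharp T'$ by at most $e^{-\pi_j}$, and $T'$ is nonempty before the last entry is made. Therefore
\[
\sharp V_j\le1+\pi_j^{-1}\log\sharp T\le(1+\log\sharp T)Le^{L+1-j}.
\]
Let $V:=\bigcup_jV_j$ and $\ell(v):=\min\{\log(L\,\sharp V_j):v\in V_j\}$. Then $\sum_ve^{-\ell(v)}\le1$.

Given $u\in S$, take $u'\in T$ with $\|u-u'\|_q\le\delta/\tau'$, and let $v\in V_j$ be the entry that removed $u'$. By convexity,
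\[
\varrho(\tau(u-v))\le\frac1{1+\delta}\,\varrho(\tau'(u'-v))+\frac\delta{1+\delta}\,\varrho\Big(\frac{\tau'(u-u')}\delta\Big)\le j+1.
\]
Thus $\ell(v)+\varrho(\tau(u-v))\le L+O(\log\tau)\le\varphi\tau^b$ for large $\tau$.
\end{proof}

The lemma controls only the sum of the length and the error, whereas a covering must control each of them. For a sum of many small sets we can trade one for the other, one summand at a time. Varying a multiplier to allocate bits is a familiar device in source coding \cite{SG}.

\begin{proposition}\label{convex}
For every $\delta>0$ there is $\eta>0$ with the following property. If $S_1,\dots,S_N$ are disjointly supported, $h^+(S_i)<\infty$, $\sum_if^+(S_i)<\varphi$ and $\max_if^+(S_i)<\eta\varphi$, then
\[
\Lambda\big(h^+(S_1+\dots+S_N)\big)\le(1+2\delta)\varphi.
\]
\end{proposition}

\begin{proof}
Let $S:=\sum_iS_i$. Choose $\varphi_i>f^+(S_i)$ with $\sum_i\varphi_i\le\varphi$ and $\varphi_i\le\eta\varphi$. Our centers will have the form $\sum_i\one_{U_i}v_i$, where $v_i$ belongs to a code $(V_i,\ell_i)$ for $S_i$ given by Lemma~\ref{code}. Since $\prod_i\sum_{V_i}e^{-\ell_i}\le1$,
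\begin{equation}\label{kraft}
\sharp\Big\{(v_1,\dots,v_N):\sum_i\ell_i(v_i)\le R\Big\}\le e^R\qquad\text{for all }R.
\end{equation}
If $q=\infty$, this gives at once $H(S,1/\tau)\le\varphi\tau^\alpha$, which proves the claim.

Let $q<\infty$, $\gamma:=b/q\in(0,1)$ and $\beta_j:=(1+\delta)^j$. Fix $J\in\N$, and then $\eta$, so that
\[
\beta_{-J}^\gamma\le1-\gamma,\qquad\beta_J^{\gamma-1}\le\gamma,\qquad\eta\beta_J^\gamma\le\delta(1-\gamma).
\]
For large $\tau$ and $|j|\le J$, let $(V_{ij},\ell_{ij})$ be the code for $S_i$ and $\varphi_i$ at the parameter $\beta_j^{1/q}\tau$. Fix $u=\sum_iu_i\in S$. There are $v_{ij}\in V_{ij}$ for which the numbers
\[
x_{ij}:=\frac{\ell_{ij}(v_{ij})}{\varphi\tau^b},\qquad y_{ij}:=\frac{\tau^q\|u_i-v_{ij}\|_q^q}{\varphi\tau^b}
\]
satisfy $x_{ij}+\beta_jy_{ij}\le\beta_j^\gamma\varphi_i/\varphi$.

To a choice of indices $j(1),\dots,j(N)$ we attach $x:=\sum_ix_{i,j(i)}$ and $y:=\sum_iy_{i,j(i)}$. Start with all indices equal to $-J$. Raise them by one, one at a time and in cyclic order, until all are equal to $J$. At each stage the indices lie in some set $\{j,j+1\}$, so that
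\[
x+\beta_jy\le\beta_{j+1}^\gamma\le(1+\delta)\beta_j^\gamma\le(1+\delta)(1-\gamma+\gamma\beta_j).
\]
Hence, at each stage, $x\le(1+\delta)(1-\gamma)$ or $y\le(1+\delta)\gamma$. By the choice of $J$, the first inequality holds at the initial stage and the second at the final stage. One step increases $x$ by at most $\eta\beta_J^\gamma$. Thus, at the first stage at which $y\le(1+\delta)\gamma$, we also have $x\le(1+2\delta)(1-\gamma)$.

Put $\varphi':=(1+2\delta)\varphi$ and $r:=(\gamma\varphi')^{1/q}$. We have found a center within distance $r\tau^{b/q-1}=r\tau^{-b/\alpha}$ of $u$ whose total length is at most $(1-\gamma)\varphi'\tau^b$. By \eqref{kraft},
\[
H(S,r\tau^{-b/\alpha})\le(1-\gamma)\varphi'\tau^b+N\log(2J+1).
\]
Therefore $h^+(S)\le r^\alpha(1-\gamma)\varphi'$, and $\Lambda(h^+(S))\le h^+(S)r^{-\alpha}+r^q\le\varphi'$.
\end{proof}

\begin{corollary}\label{crit}
Let $h^+(K)<\infty$ and $0\le\varphi<\infty$. Suppose that for every small $\delta>0$ there are disjointly supported sets $S_1,\dots,S_N$ and a set $S'$, all depending on $\delta$, such that $h^+(K)\le h^+(S_1+\dots+S_N+S')$ and, as $\delta\to0$,
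\[
h^+(S')\to0,\qquad\max_ih^+(S_i)\to0,\qquad\sum_if^+(S_i)\le\varphi+o(1).
\]
Then $\Lambda(h^+(K))\le\varphi$.
\end{corollary}

\begin{proof}
By Lemma~\ref{basic}, $\max_if^+(S_i)\to0$. Proposition~\ref{convex}, applied with any number larger than $\varphi$, gives $\limsup_{\delta\to0}\Lambda(h^+(\sum_iS_i))\le\varphi$. We conclude by \eqref{calc}.
\end{proof}

\section{Integer smoothness}\label{integer}

\noindent
In this section $s=m$ and $K$ is an admissible ball. For a cube $Q$, a symmetric $m$-tensor $A$ and $t>0$, put
\[
S(Q,A,t):=\{w\in W_c(Q):\|A+\nabla^mw\|_{L^p(Q)}\le t\}.
\]
Since $\nabla^mw$ has mean zero, this set is nonempty exactly when $|A||Q|^{1/p}\le t$. In that case its elements satisfy $[w]_{\R^n}\le2t$. By Lemma~\ref{small} and by scaling,
\begin{gather}
h^+(S(Q,A,t))\le Ct^\alpha|Q|^{1-\sigma/s},\qquad S(Q,A,t)^{(k)}\subset S(Q,A,t),\label{model1}\\
f^+(S(Q,A,t))=t^b|Q|^{1-b/p}f^+\big(S(Q_0,|Q|^{1/p}A/t,1)\big).\label{model2}
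\end{gather}
We define
\[
f_1:=\sup_{|A|\le1}f^+(S(Q_0,A,1))<\infty.
\]
Near a fixed function we freeze the $m$-th gradient on small cubes, as in the blow-up method of Fonseca and M\"uller \cite{FM}.

\begin{lemma}[Localization]\label{local}
Let $u_0$ belong to the closure of $K$ in $Y$, and let $\delta>0$. There are a neighborhood $\mathcal N$ of $u_0$ in $Y$, disjoint cubes $Q_1,\dots,Q_N\subset\Omega$, polynomials $P_i$ of degree at most $m$, and a compact set $Z$, with
\[
|Q_i|\le\delta,\qquad|Z|\le\delta,\qquad\Omega\setminus Z\subset\textstyle\bigcup_iQ_i,
\]
such that the following holds. For each $u\in K\cap\mathcal N$ there are $\bar u\in X$ and $w_i\in W_c(Q_i)$ with
\begin{itemize}
\item[$(a)$] $\bar u=P_i$ in $Q_i$, and $u=P_i+w_i$ in $Q_i\setminus Z$;
\item[$(b)$] $[\bar u+\sum_iw_i]_\Omega\le[u]_\Omega+\delta$ and $\|\bar u-u\|_Y\le\delta$.
\end{itemize}
\end{lemma}

\begin{proof}
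The function $g:=\nabla^{m-1}u_0$ lies in $W^{1,p}(\Omega)$ if $p>1$, and in $BV(\Omega)$ if $p=1$. Let $A(x)$ be the density of the absolutely continuous part of $\nabla^mu_0$, and let $Q$ be the cube of center $x$ and side $r$. By the differentiability theorems for $BV$, Sobolev and Lipschitz functions \cite[Sections 6.1--6.2]{EG}, for a.e.\ $x\in\Omega$,
\[
\|g-g(x)-A(x)(\cdot-x)\|_{L^p(Q)}=o(r|Q|^{1/p})\qquad\text{as }r\to0.
\]
Let $P$ be the polynomial such that $\nabla^{m-1}P=g(x)+A(x)(\cdot-x)$ and $\nabla^j(u_0-P)$ has mean zero on $Q$ for $j<m-1$. By the Poincar\'e inequality,
\[
e(u_0,Q,P):=\sum_{j<m}r^{j-m}\|\nabla^j(u_0-P)\|_{L^p(Q)}=o(|Q|^{1/p}).
\]
Fix $\lambda\in(0,1/4)$ and then $\xi\in(0,1)$. By Vitali's covering theorem there are finitely many disjoint cubes $\hat Q_i\Subset\Omega$ of sides $r_i\le\lambda$, and polynomials $P_i$, such that $|\Omega\setminus\bigcup_i\hat Q_i|\le\lambda$ and the open set
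\[
\mathcal N:=\{u\in Y:e(u,\hat Q_i,P_i)<\xi|\hat Q_i|^{1/p}\text{ for all }i\}
\]
contains $u_0$. Let $Q_i$ and $Q_i'$ be the cubes concentric with $\hat Q_i$ of sides $(1-\lambda)r_i$ and $(1-2\lambda)r_i$. Put $Z:=\overline\Omega\setminus\bigcup_iQ_i'$. Then $|Z|\le\lambda+2n\lambda|\Omega|$.

Take $\zeta_i\in C_c^\infty(\hat Q_i)$ equal to $1$ on $Q_i$, and $\chi_i\in C_c^\infty(Q_i)$ equal to $1$ on $Q_i'$. We choose them with values in $[0,1]$ and with $j$-th derivatives bounded by $C_\lambda r_i^{-j}$ for $j\le m$. For $u\in K\cap\mathcal N$ put
\[
\bar u:=u-\sum_i\zeta_i(u-P_i),\qquad w_i:=\chi_i(u-P_i).
\]
Then $\bar u\in X$ and $(a)$ holds. Let $A_i:=\nabla^mP_i$ and $\psi_i:=\zeta_i-\chi_i\in[0,1]$. The function $\bar u+\sum_lw_l$ equals $u$ outside the cubes $\hat Q_i$, while in $\hat Q_i$
\[
\nabla^m\Big(\bar u+\sum_lw_l\Big)=(1-\psi_i)\nabla^mu+\psi_iA_i+G_i,\qquad\|G_i\|_{L^p(\hat Q_i)}\le C_\lambda\xi|\hat Q_i|^{1/p}.
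\]
Let $\phi_i\in C_c^\infty(\hat Q_i)$ be a rescaling of a fixed nonnegative bump, with $\int\phi_i=1$. One integration by parts in $\int\phi_i\nabla^m(u-P_i)$ gives
\[
|A_i|\le\int\phi_i|\nabla^mu|\,dx+C\xi.
\]
If $p=\infty$, it follows that $[\bar u+\sum_iw_i]_\Omega\le[u]_\Omega+C_\lambda\xi$. If $p<\infty$, it follows that $\sum_i|A_i|^p|\hat Q_i|\le C$. Since $\psi_i$ vanishes outside a fraction $2n\lambda$ of $\hat Q_i$, we then get
\[
\Big[\bar u+\sum_iw_i\Big]_\Omega\le[u]_\Omega+C\lambda^{1/p}+C_\lambda\xi.
\]
In the same way $[\bar u-u]_\Omega\le C+C_\lambda\xi$, while $\|\bar u-u\|_{W^{m-1,p}(\Omega)}\le C_\lambda\xi$. None of these constants depends on the cubes or on $u$. As $W^{m,p}(\Omega)$ embeds compactly in $Y$, we have $\|\bar u-u\|_Y\to0$ uniformly as $\xi\to0$. We conclude by taking first $\lambda$ and then $\xi$ small.
\end{proof}

\begin{proposition}\label{intprop}
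We have $\Lambda(h^+(K))\le f^-(K)$ and $\Lambda(h^+(K))\le f_1|\Omega|^{1-b/p}$.
\end{proposition}

\begin{proof}
Both $h^+(K)$ and $f^-(K)$ are finite, by Proposition~\ref{BSprop} and Lemma~\ref{basic}. Fix $\delta\in(0,1)$. The closure of $K$ in $Y$ is compact, so finitely many of the neighborhoods from Lemma~\ref{local} cover $K$. By \eqref{calc}, one of them satisfies $h^+(K\cap\mathcal N)=h^+(K)$.

For $u\in K\cap\mathcal N$, round $\|A_i+\nabla^mw_i\|_{L^p(Q_i)}$ up to a positive multiple $t_i$ of $\delta/N$, where $A_i=\nabla^mP_i$. By $(a)$ and $(b)$, $|t|_p\le1+2\delta$. Only finitely many vectors $t$ occur, so $t$ is constant on a nonempty set $K'\subset K\cap\mathcal N$ with $h^+(K')=h^+(K)$. Put
\[
S_i:=S(Q_i,A_i,t_i),\qquad S':=\Big\{u-\sum_iw_i:u\in K'\Big\}.
\]
Then $K'\subset\sum_iS_i+S'$. An element of $S'$ is the sum of the fixed function $\sum_i\one_{Q_i\setminus Z}P_i$ and of $\one_{Z\cap\Omega}(Eu-\sum_iw_i)$, where $[Eu-\sum_iw_i]_{\R^n}\le C$. By Lemma~\ref{small} and \eqref{model1},
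\[
h^+(S')+\max_ih^+(S_i)\le C\delta^{1-\sigma/s},
\]
with $C$ independent of $\delta$.

Now fix one $u\in K'$. Let $v:=\bar u+\sum_iw_i'$, with arbitrary $w_i'\in S_i^{(k_i)}$. Then $v\in X$, it agrees with $\bar u+\sum_iw_i$ outside the cubes, and $[v]_{Q_i}\le t_i$ by \eqref{model1}. Hence $[v]_\Omega\le[u]_\Omega+2\delta$. By \eqref{lower}, also $\|v-u\|_Y\le2\delta$ when all the $k_i$ are large. Thus $v\in(1+C\delta)K$ by \eqref{adm}, and Lemma~\ref{tile} gives
\[
\sum_if^+(S_i)\le(1+C\delta)^bf^-(K).
\]
On the other hand, \eqref{model2} and H\"older's inequality give
\[
\sum_if^+(S_i)\le f_1\sum_it_i^b|Q_i|^{1-b/p}\le(1+2\delta)^bf_1|\Omega|^{1-b/p}.
\]
Both claims now follow from Corollary~\ref{crit}.
\end{proof}

\section{Fractional smoothness}\label{frac}

\noindent
In this section $0<\theta<1$. The seminorm is nonlocal, so we first estimate the interaction between disjoint sets. For $w\in W_c(U)$ put
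\[
\langle w\rangle_U:=\big\|\dist(\cdot,\R^n\setminus U)^{-\theta}\nabla^mw\big\|_{L^p(U)}.
\]
This quantity scales like $[w]_U$ in \eqref{scal}.

\begin{lemma}\label{glue}
If $U_1,\dots,U_N$ are disjoint bounded open sets and $w_i\in W_c(U_i)$, then
\[
\Big[\sum_iw_i\Big]_{\R^n}\le\big|([w_i]_{U_i})_i\big|_p+C_0\big|(\langle w_i\rangle_{U_i})_i\big|_p,\qquad C_0=C_0(n,p,\theta).
\]
\end{lemma}

\begin{proof}
Let $g:=\nabla^m\sum_iw_i$. The pairs $(x,y)\in\bigcup_iU_i\times U_i$ give the first term. For the other pairs use $|g(x)-g(y)|\le|g(x)|+|g(y)|$, and note that $x\in U_i$ forces $|x-y|\ge d:=\dist(x,\R^n\setminus U_i)$. This suffices if $p=\infty$. If $p<\infty$, use also $\int_{|z|\ge d}|z|^{-n-\theta p}dz=Cd^{-\theta p}$.
\end{proof}

Next we remove the low frequencies at almost no cost in the seminorm. Subtracting a single mollification may increase the seminorm by a fixed factor. We therefore average over many scales, in the manner of de la Vall\'ee Poussin means.

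\begin{lemma}\label{smooth}
Let $K$ be bounded in $W^{s,p}(\Omega)$ and let $\delta,\xi>0$. There is a linear operator $T$, bounded from $W^{s,p}(\Omega)$ to $W^{l,\infty}(\R^n)$ for every $l$, such that
\[
[u-Tu]_\Omega\le[u]_\Omega+\delta,\qquad\|u-Tu\|_{W^{m,p}(\Omega)}\le\xi\qquad\text{for all }u\in K.
\]
\end{lemma}

\begin{proof}
Let $\phi_r$ be a standard mollifier, $g:=\nabla^mEu$ and $g_r:=\phi_r*g$. Write
\[
Dg(x,z):=|z|^{-\theta}(g(x+z)-g(x)),
\]
and let $\|\cdot\|_*$ be the norm of $L^p(\R^n\times\R^n,|z|^{-n}dx\,dz)$. Then $\|Dg\|_*\le C$ for $u\in K$. By H\"older's inequality,
\[
\|g-g_r\|_p+r\|\nabla g_r\|_p\le Cr^{-n}\int_{|z|<r}\|g(\cdot+z)-g\|_p\,dz\le Cr^\theta.
\]
Hence $\|Dg_r(\cdot,z)\|_p\le C(|z|/r)^{1-\theta}$ and $\|D(g-g_r)(\cdot,z)\|_p\le C(r/|z|)^\theta$. For $L>1$ it follows that
\begin{equation}\label{split}
D(g-g_r)=\one_{\{|z|<r/L\}}Dg+\one_{\{r/L\le|z|<Lr\}}D(g-g_r)+G_r,
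\end{equation}
where $\|G_r\|_*\le C(L^{\theta-1}+L^{-\theta})$.

Let $r_j:=r_0L^{-2j}$ and $Tu:=J^{-1}\sum_{j=1}^J\phi_{r_j}*Eu$. We average \eqref{split} over $r=r_1,\dots,r_J$. The average of the first terms is pointwise at most $|Dg|$. The second terms are supported on disjoint sets of values of $z$, and $\|D(g-g_r)(\cdot,z)\|_p\le2\|Dg(\cdot,z)\|_p$. So their average has norm at most $2\|Dg\|_*/J$. Restricting to $x,x+z\in\Omega$, we obtain
\[
[u-Tu]_\Omega\le[u]_\Omega+C(J^{-1}+L^{\theta-1}+L^{-\theta}).
\]
Moreover $\|u-Tu\|_{W^{m,p}(\Omega)}\le Cr_0^\theta$ for $r_0\le1$. We take $J$ and $L$ large and $r_0$ small.
\end{proof}

For every $s>0$, integer or not, we set
\begin{equation}\label{f0}
K_0^\eta(\Omega):=\{u\in K_0(\Omega):\|u\|_Y\le\eta\},\qquad f_0(\Omega):=\inf_{\eta>0}f^-(K_0^\eta(\Omega)).
\end{equation}

\begin{proposition}\label{fracprop}
Let $0<\theta<1$, and let $K$ be bounded in $W^{s,p}(\Omega)$, with $[u]_\Omega\le1$ on $K$. Then $\Lambda(h^+(K))\le f_0(\Omega)$.
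\end{proposition}

\begin{proof}
Fix $\eta>0$ and $\delta\in(0,1)$. Choose disjoint cubes $Q_1,\dots,Q_N\subset\Omega$ with $|Q_i|\le\delta$, and cubes $Q_i'\Subset Q_i$, such that $Z:=\overline\Omega\setminus\bigcup_iQ_i'$ has measure at most $\delta$. Let $\chi_i\in C_c^\infty(Q_i)$ take values in $[0,1]$ and equal $1$ on $Q_i'$. With $T$ as in Lemma~\ref{smooth}, put $w_i:=\chi_i(u-Tu)$ for $u\in K$.

The function $\nabla^mw_i$ is the sum of $\chi_i\nabla^m(u-Tu)$ and of a term whose norm in $W^{1,p}(Q_i)$ is $O(\xi)$. Since $\chi_i$ is Lipschitz and has compact support, for small $\xi$ we have
\[
[w_i]_{Q_i}\le[u-Tu]_{Q_i}+\delta/N,\qquad\langle w_i\rangle_{Q_i}\le\delta/N.
\]
Round $[w_i]_{Q_i}$ up to a positive multiple $t_i$ of $\delta/N$. Then $|t|_p\le1+3\delta$. By \eqref{calc}, $t$ is constant on a nonempty set $K'\subset K$ with $h^+(K')=h^+(K)$. Put
\[
S_i:=\{w\in W_c(Q_i):[w]_{Q_i}\le t_i,\ \langle w\rangle_{Q_i}\le\delta/N\},\qquad S':=\Big\{u-\sum_iw_i:u\in K'\Big\}.
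\]
Then $K'\subset\sum_iS_i+S'$, and
\[
u-\sum_iw_i=\one_{\Omega\setminus Z}Tu+\one_{Z\cap\Omega}\Big(Eu-\sum_iw_i\Big).
\]
Proposition~\ref{BSprop}, applied in $W^{l,\infty}$ with $l>s$, gives $h^+(\one_\Omega TK)=0$. So Lemmas~\ref{small} and~\ref{glue} yield $h^+(S')+\max_ih^+(S_i)\le C\delta^{1-\sigma/s}$.

Finally, apply Lemma~\ref{glue} to all the small cubes of the tilings. It shows that the elements of $\sum_iS_i^{(k_i)}$ satisfy $[w]_{\R^n}\le|t|_p+C_0\delta$. By \eqref{lower}, they lie in $(1+C\delta)K_0^\eta(\Omega)$ when the $k_i$ are large. Lemma~\ref{tile} gives $\sum_if^+(S_i)\le(1+C\delta)^bf^-(K_0^\eta(\Omega))$, and Corollary~\ref{crit} concludes the proof.
\end{proof}

\section{The Weyl law}\label{weyl}

\noindent
We return to general $s$. By \eqref{adm} with $u=0$, an admissible ball $K$ satisfies $K_0^\eta(\Omega)\subset(1+C\eta)K$. Hence
\begin{equation}\label{below}
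f^-(K)\ge f_0(\Omega)\qquad\text{if $K$ is admissible or }K=K_0(\Omega).
\end{equation}

\begin{lemma}\label{volume}
We have $f_0(\Omega)=f_0(Q_0)|\Omega|^{1-b/p}$ and $f_0(Q_0)>0$. If $s$ is an integer, then $f^-(K_0(\Omega))=f_0(\Omega)$.
\end{lemma}

\begin{proof}
Let $\Omega'$ be another bounded Lipschitz domain. By Vitali's theorem, $\Omega$ contains finitely many sets $\Omega_j=x_j+r_j\Omega'$ with disjoint closures, with all $r_j$ as small as we wish, and with $V:=\sum_jr_j^n$ as close as we wish to $|\Omega|/|\Omega'|$. Put
\[
D_jw(x):=V^{-1/p}r_j^s\,w((x-x_j)/r_j).
\]
By \eqref{scal}, $D_j$ multiplies the seminorm by $(r_j^n/V)^{1/p}$, and it is a similarity of $L^q$ of ratio $V^{-1/p}r_j^{n/b}$. Lemma~\ref{basic} gives
\[
f^-\Big(\sum_jD_jB\Big)\ge V^{1-b/p}f^-(B)\qquad\text{for }\emptyset\ne B\subset K_0(\Omega').
\]
Fix $\eta>0$. If $s$ is an integer, then $\sum_jD_jK_0(\Omega')\subset K_0^\eta(\Omega)$ once the $r_j$ are small. Therefore
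\[
f_0(\Omega)\ge(|\Omega|/|\Omega'|)^{1-b/p}f^-(K_0(\Omega')).
\]
With $\Omega'=\Omega$, this and \eqref{below} give the last claim.

If $s$ is not an integer, apply Lemma~\ref{glue} to disjoint neighborhoods of the sets $\overline\Omega_j$. It shows that $\sum_jD_jK_0^{\eta'}(\Omega')\subset(1+\eta)K_0^\eta(\Omega)$ for small $\eta'$. In both cases we obtain
\[
f_0(\Omega)\ge(|\Omega|/|\Omega'|)^{1-b/p}f_0(\Omega').
\]
Exchanging the two domains gives equality.

For positivity, let $S:=\{0,w\}$ with $0\ne w\in C_c^\infty(Q_0)$ small. By \eqref{lower}, and by Lemma~\ref{glue} if $\theta>0$, we have $S^{(k)}\subset K_0^\eta(Q_0)$ for every $\eta$ and all large $k$. If $\tau\|w\|_q>2$, the uniform measure gives $F(\tau S)\ge-\log((1+e^{-1})/2)>0$. Now apply Lemma~\ref{tile}.
\end{proof}

\noindent
$\bullet$ {\it Proof of Theorem \ref{main1}.}
We have $\Lambda(h^+(K))\le f^-(K)$. For integer $s$ this is Proposition~\ref{intprop}. Otherwise it follows from Proposition~\ref{fracprop} and \eqref{below}. On the other hand, Lemma~\ref{basic} gives $f^\pm(K)\le\Lambda(h^\pm(K))$. Hence $h^-(K)=h^+(K)=:h(K)$ and
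\begin{equation}\label{equal}
f^-(K)=f^+(K)=\Lambda(h(K)).
\end{equation}
The limit is finite by Proposition~\ref{BSprop}, and positive by \eqref{below} and Lemma~\ref{volume}.\hfill$\Box$

\medskip
\noindent
$\bullet$ {\it Proof of Theorem \ref{main2}.}
Define $\kappa_0$ by $\Lambda(\kappa_0)=f_0(Q_0)$. By \eqref{expo},
\[
\Lambda(\kappa|\Omega|^{1-\sigma/s})=\Lambda(\kappa)|\Omega|^{1-b/p}\qquad\text{for all }\kappa\ge0.
\]
If $s$ is not an integer, then Proposition~\ref{fracprop}, \eqref{below} and \eqref{equal} give $\Lambda(h(K))=f_0(\Omega)$ for all the classes considered. The theorem then follows from Lemma~\ref{volume}, with $\kappa_1:=\kappa_0$.

Let $s=m$, and define $\kappa_1$ by $\Lambda(\kappa_1)=f_1$. Part $(ii)$ and the formula for $K_0(\Omega)$ follow from Proposition~\ref{intprop}, Lemma~\ref{volume}, \eqref{below} and \eqref{equal}. In particular $\kappa_0\le\kappa_1$. The inclusion $S(Q_0,A,1)\subset2K_0(Q_0)$ gives $f_1\le2^bf_0(Q_0)$, that is, $\kappa_1\le2^\alpha\kappa_0$.

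\smallskip
\noindent\underline{\it Step 1.} We prove the formula for $K_M(\Omega)$. For $|A|\le1$, let $P$ be the homogeneous polynomial of degree $m$ with $\nabla^mP=|\Omega|^{-1/p}A$. Let $M$ be so large that $\|P\|_{L^q(\Omega)}\le M-1$ for all such $A$. Given disjoint cubes $Q_1,\dots,Q_N\subset\Omega$, put
\[
S_i:=S\big(Q_i,|\Omega|^{-1/p}A,(|Q_i|/|\Omega|)^{1/p}\big).
\]
By \eqref{model1} and \eqref{lower}, $P+\sum_iS_i^{(k_i)}\subset K_M(\Omega)$ for large $k_i$. Lemma~\ref{tile} and \eqref{model2} give
\[
f^-(K_M(\Omega))\ge|\Omega|^{-b/p}\sum_i|Q_i|\,f^+(S(Q_0,A,1)).
\]
Taking the supremum over the cubes and over $A$, we get $f^-(K_M(\Omega))\ge f_1|\Omega|^{1-b/p}$. Together with $(ii)$, this completes $(i)$.

\smallskip
\noindent\underline{\it Step 2.} We prove $(iii)$. If $p=2$ and the norm is Euclidean, then $A$ is orthogonal to $\nabla^mw$ in $L^2(Q_0)$. So $S(Q_0,A,1)\subset K_0(Q_0)$ and $\kappa_1\le\kappa_0$.

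Let $m=1$ or $n=1$, let $0<|A|\le1$, and let $\delta>0$. There is $g\in W^{m,\infty}(\R^n)$, with compact support in $Q_0$ and $|\nabla^mg|\le|A|$, such that $\nabla^mg\equiv A$ or $\nabla^mg\equiv-A$ on each of finitely many disjoint cubes of total measure at least $1-\delta$. Indeed, for $m=1$ take
\[
g(x):=\min\big\{\dist(A\cdot x,\lambda\mathbb Z),\ c\,(\dist(x,\R^n\setminus Q_0)-\lambda)_+\big\},
\]
with first $c$ and then $\lambda$ small. For $n=1$ take a translate of
\[
A\,\one_{[0,\lambda]}*\one_{[0,\lambda]}*\one_{[0,2\lambda]}*\dots*\one_{[0,2^{m-1}\lambda]},\qquad2^m\lambda=1-\delta,
\]
where the convolution has $m+1$ factors. Since $S(Q,-A,t)=-S(Q,A,t)$, the argument of Step 1 with $g$ in place of $P$ gives $f^-(K_0(Q_0))\ge(1-\delta)f^+(S(Q_0,A,1))$. For $A=0$ this inequality follows from \eqref{equal}. Hence $\kappa_0\ge\kappa_1$.\hfill$\Box$

\section{On the constant}\label{const}

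\subsection{Least favorable sources}
We use the elementary properties of mutual information and of the rate-distortion function, for which see \cite{Ber}.

\medskip
\noindent
$\bullet$ {\it Proof of Theorem \ref{main3}.}
Let $\mathsf V$ be the center nearest to $\mathsf U$ in an optimal covering of $K$. This shows that $\mathcal R(\mu,\eps)\le H(K,\eps)$.

Conversely, let $(\mathsf U,\mathsf V)$ be any finitely valued pair with $\mathsf U$ of law $\mu$. Jensen's inequality, applied to the conditional law of $\mathsf U$ given each value of $\mathsf V$, yields
\[
I(\mathsf U;\mathsf V)+\mathbb E\,\varrho(\tau(\mathsf U-\mathsf V))\ge\inf_v\Big(-\log\int e^{-\varrho(\tau(u-v))}d\mu(u)\Big).
\]
Thus $\sup_\mu\mathcal R(\mu,\eps)\ge F(\tau K)-(\tau\eps)^q$. Let $r$ attain the infimum that defines $\Lambda(h(K))$, and choose $\tau$ so that $\eps=r\tau^{-b/\alpha}$. By \eqref{equal},
\[
\liminf_{\eps\to0}\eps^\alpha\sup_\mu\mathcal R(\mu,\eps)\ge r^\alpha\big(\Lambda(h(K))-r^q\big)=h(K).
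\]
This proves the first claim. It also shows that the supremum in the second claim is at least $\kappa_0$.

Now let $s$ be an integer and let $\mu$ be supported in $K_0(Q_0)$. Take independent $\mathsf U_j$ of law $\mu$ and put $\mathsf U:=\sum_{j=1}^{k^n}k^{-s}\mathsf U_j\circ a_j\in K_0(Q_0)$. Let $\mathsf V$ be the nearest center in an optimal $k^{-s}\eps$-covering of $K_0(Q_0)$, and put $\mathsf V_j:=k^s\one_{Q_0}(\mathsf V\circ a_j^{-1})$. If $q<\infty$, then $k^{-n}\sum_j\|\mathsf U_j-\mathsf V_j\|_q^q\le\eps^q$. If $q=\infty$, then $\|\mathsf U_j-\mathsf V_j\|_\infty\le\eps$ for each $j$. By independence, and because $\mathcal R(\mu,\eps)$ is a convex non-increasing function of $\eps^q$ when $q<\infty$,
\[
H(K_0(Q_0),k^{-s}\eps)\ge I(\mathsf U;\mathsf V)\ge\sum_jI(\mathsf U_j;\mathsf V_j)\ge k^n\mathcal R(\mu,\eps).
\]
Dividing by $k^n$ and letting $k\to\infty$, we get $\mathcal R(\mu,\eps)\le\kappa_0\eps^{-\alpha}$.\hfill$\Box$

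\subsection{Large smoothness}
We work on the torus $\R^n/\mathbb Z^n$. Let $\dot W^{m,p}$ be the space of functions of mean zero with norm $\|\nabla^mu\|_p$. For $a\in\R$, let $\dot H^a$ have the norm $(\sum_{\xi\ne0}|2\pi\xi|^{2a}|\hat u(\xi)|^2)^{1/2}$, so that $\dot H^m=\dot W^{m,2}$ isometrically.

For a compact linear map $\mathcal A\to\mathcal B$, let $e(\mathcal A,\mathcal B;x)$ be the infimum of those $\eps$ for which the image of the unit ball has $\eps$-entropy at most $x$. For a composition,
\begin{equation}\label{mult}
e(\mathcal A,\mathcal C;x+y)\le e(\mathcal A,\mathcal B;x)\,e(\mathcal B,\mathcal C;y).
\end{equation}
We need the known Hilbert space case \cite{LP,GL}: if an ellipsoid has $(c_1+o(1))\eps^{-\beta}$ semiaxes larger than $\eps$, then its $\eps$-entropy is $(c_1/\beta+o(1))\eps^{-\beta}$. Counting lattice points, we get for $d>0$
\begin{equation}\label{hilb}
e(\dot H^{a+d},\dot H^a;x)\sim\Big(\frac{cd}x\Big)^{d/n}\quad\text{as }x\to\infty,\qquad c:=\frac{\omega_n}{n(2\pi)^n}.
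\end{equation}

\medskip
\noindent
$\bullet$ {\it Proof of Theorem \ref{main4}.}
Let $m>2n$. Below, $C$ depends only on $n$, and $x$ is large. The periodic functions with $\max\{[u]_{Q_0},|\int_{Q_0}u|\}\le1$ form an admissible ball on $Q_0$. It is the sum of the unit ball of $\dot W^{m,p}$ and a segment. By Theorems~\ref{main1} and~\ref{main2},
\begin{equation}\label{per}
e(\dot W^{m,p},L^q;x)\sim(h/x)^{m/n},\qquad\text{where}\quad\kappa_0\le h\le\kappa_1\le2^{n/m}\kappa_0.
\end{equation}
Proposition~\ref{BSprop} with $s=n$ gives
\[
e(\dot W^{n,1},L^2;x)+e(\dot H^n,L^\infty;x)+e(L^1,\dot H^{-n};x)\le C/x.
\]
In the last term the mean is discarded, and we use that $(-\Delta)^{-n/2}$ maps $L^1$ boundedly into the periodic space $B^n_{1,\infty}$.

For $j\le m$, write $\nabla^ju$ in an orthonormal basis of the symmetric tensors. There are at most $D:=(m+1)^n$ components $g_l$, and $\sum_l|\nabla^ng_l|^2=|\nabla^{j+n}u|^2$. Cover each component with entropy $x/D$, and double the radius in order to move the centers into the set. Taking $j=m-n$ and $j=m$, we obtain
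\[
e(\dot W^{m,p},\dot H^{m-n};x)+e(\dot H^{m+n},\dot W^{m,p};x)\le CD^{3/2}/x.
\]
Now apply \eqref{mult} to the two chains
\[
\dot W^{m,p}\to\dot H^{m-n}\to\dot H^n\to L^q,\qquad\dot H^{m+n}\to\dot W^{m,p}\to L^q\to\dot H^{-n},
\]
assigning entropies $x/m$, $x$ and $x/m$ to the three arrows. Letting $x\to\infty$ and using \eqref{hilb} and \eqref{per}, we find
\begin{align*}
\Big(\frac h{1+2/m}\Big)^{m/n}&\le Cm^2D^{3/2}\big(c(m-2n)\big)^{m/n-2},\\
\Big(\frac{c(m+2n)}{1+2/m}\Big)^{m/n+2}&\le Cm^2D^{3/2}h^{m/n}.
\end{align*}
Taking logarithms gives $|\log(h/(cm))|\le Cm^{-1}\log m$. By \eqref{per}, the same estimate holds for $\kappa_0$ and $\kappa_1$.\hfill$\Box$

\end{document}
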